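\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\WW}{\mathcal W}
\newcommand{\KK}{\mathcal K}
\newcommand{\UU}{\mathcal U}
\newcommand{\Hm}{\operatorname{Hm}}

\title[Self-translating surfaces as singularity models]{Self-translating surfaces of every genus as singularity models of the mean curvature flow in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Self-translating surfaces are the expected models for Type II singularities of the mean curvature flow. We prove that every nondegenerate self-translating surface $M\subset\R^3$ with $k$ paraboloidal ends does occur in this way. There is a closed immersed surface which shrinks to a point, whose tangent flow is a cylinder of multiplicity $k$, and whose blow-up at the points of maximal curvature is $M$. We verify nondegeneracy for the travelling catenoids, for the three-ended surfaces of D\'avila, del Pino and Nguyen, and for translators that we obtain from symmetric nondegenerate minimal surfaces of finite total curvature. In particular, embedded translators of every genus are singularity models of compact surfaces. By a theorem of Bamler and Kleiner, these compact surfaces cannot be chosen embedded.
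\end{abstract}

\maketitle

\section{Introduction}

A family $\Sigma(t)$ of oriented immersed surfaces in $\R^3$ moves by mean curvature when its velocity $V$ along the unit normal $\nu$ equals $H$, the trace of the second fundamental form $A$. We write points as $X=(x,z)\in\R^2\times\R$, and set $r=|x|$ and $\nu_z=\nu\cdot e_z$.

The flow of a closed surface becomes singular at a finite time, say $t=0$. The singularity is of Type II if $|t|\max|A|^2$ is unbounded. Magnification about points of large curvature then produces an eternal solution. The natural candidates for it are the flows $M+te_z$, where $M$ is a \emph{translator}:
\begin{equation}\label{translator}
H=\nu_z .
\end{equation}
For mean convex flows the limit is known to be of this form \cite{Ham,HS}.

\medskip
The rotationally symmetric solutions of \eqref{translator} are the \emph{travelling paraboloid}, or bowl,
\[
\PP=\{z=F(r)\},\qquad F(0)=0,\qquad F(r)=\tfrac12r^2-\log r+O(1)\ \text{ as }r\to\infty,
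\]
and the two-ended \emph{travelling catenoids} $\WW$ \cite{AW,CSS}. D\'avila, del Pino and Nguyen \cite{DPN} desingularized a transversal union $\PP\cup\WW$ and found embedded translators $M_\ve$ with three ends and genus of order $1/\ve$. Smith \cite{Sm} obtained three-ended examples from small copies of the Costa--Hoffman--Meeks surfaces.

\subsection*{Translators as singularity models}
The problem which motivates \cite{DPN} is to decide whether a given translator, convex or not, is the blow-up of a Type II singularity. Angenent and Vel\'azquez \cite{AV} showed that $\PP$ is, and the grim reaper arises from immersed curves \cite{Ang}. For closed \emph{embedded} surfaces the answer is now complete. It follows from the multiplicity one theorem of Bamler and Kleiner \cite{BK} that $\PP$ is the only nonflat translator that can appear; see \cite{HMW}.

In $\R^3$ the problem is therefore one about immersed surfaces. Hoffman, Mart\'in and White \cite{HMW} raise it in this form for their translating annuli, and Sun and Wang \cite{SW} raise a related question in higher dimensions. Large classes of shrinkers have been realized as tangent flows \cite{CLSZ}, and Buzano and Nguyen \cite{BN} have described the minimal surfaces which bubble off a tangent flow of an immersed surface. We know of no earlier example in which a translator of positive genus, or one with several paraboloidal ends, is a singularity model in $\R^3$.

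\subsection*{Main result: singularities with a prescribed translator}
The Jacobi operator of a translator $M$ is
\[
L_M=\Delta+\nabla z\cdot\nabla+|A|^2 .
\]
It is symmetric in $L^2(M,e^z)$ and annihilates the components of $\nu$.

\begin{definition}
A complete, connected, oriented, immersed translator $M$ has \emph{$k$ paraboloidal ends} if, outside a compact set, it consists of $k\ge1$ graphs
\[
z=F(r)+a_j+v_j(x),\qquad r>r_0,\quad j=1,\dots,k,
\]
where $a_j\in\R$, and $v_j$ and each of its derivatives is $O(e^{-cr^2})$ for some $c>0$. We call $M$ \emph{nondegenerate} if there is a compact group $G\subset O(2)$ of symmetries of $M$, acting on $x$ and preserving each end, such that $L_MZ=0$ has no nonzero $G$-invariant solution in $L^2(M,e^z)$.
\end{definition}

The ends are required to share an axis. For embedded surfaces this is automatic, because translates of $\PP$ with different axes meet outside every compact set.

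\begin{theorem}\label{main}
Let $M$ be a nondegenerate translator of genus $g$ with $k$ paraboloidal ends, and let $m\ge4$ be even. There is a smooth mean curvature flow $\Sigma(t)$, $t_0<t<0$, of a closed connected immersed surface of genus $2g+k-1$, and there are functions
\[
d(t)=(1+o(1))\,(m|t|)^{1/m},\qquad \ell(t)=d(t)^{m-1},
\]
such that the following hold as $t\to0$.
\begin{enumerate}
\item[(i)] $\Sigma(t)$ shrinks to the origin, and $|t|^{-1/2}\Sigma(t)$ converges locally smoothly to $k$ copies of the cylinder $\{r=\sqrt2\}$.
\item[(ii)] $\Sigma(t)$ is symmetric about $\{z=0\}$, and $\ell^{-1}(\Sigma(t)+d\,e_z)$ converges locally smoothly to $M$.
\item[(iii)] $\ell\max_{\Sigma(t)}|A|\to\max_M|A|$, and the maximum is attained only within distance $O(\ell)$ of $\pm d\,e_z$.
\end{enumerate}
Thus the singularity is of Type II, with curvature of order $|t|^{-1+1/m}$, and every blow-up at points of maximal curvature is similar to $M$.
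\end{theorem}

The second result supplies translators to which Theorem \ref{main} applies. Part (c) makes precise one direction of the parallel with minimal surfaces suggested in \cite{DPN}. For the Costa--Hoffman--Meeks surfaces, the existence statement in (c) is due to Smith \cite{Sm}.

\begin{theorem}\label{examples}
\textup{(a)} $\PP$ and all travelling catenoids are nondegenerate.

\textup{(b)} The surfaces $M_\ve$ of \cite{DPN} are nondegenerate for all small $\ve$.

\textup{(c)} Let $N$ be a complete, connected, embedded, nonflat minimal surface of finite total curvature with horizontal ends, invariant under a compact group $G\subset O(2)$. Assume that every bounded $G$-invariant Jacobi field of $N$ is a multiple of $\nu_z$. Then for small $\ve>0$ there are embedded nondegenerate translators $N_\ve$ with paraboloidal ends, diffeomorphic to $N$, such that $\ve^{-1}N_\ve\to N$ locally smoothly.
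\end{theorem}

The bounded Jacobi fields of the Costa--Hoffman--Meeks surface of genus $g\ge1$ are generated by the translations and by the rotation about the vertical axis \cite{Nay,Mor}. So (c) applies, with $G$ generated by the reflections in its $g+1$ vertical planes of symmetry. Genus zero is covered by $\WW$.

\begin{corollary}
For every $g\ge0$, some complete embedded nonconvex translator of genus $g$ is the Type II blow-up of a closed immersed surface in $\R^3$. The same is true of every travelling catenoid, and of the surfaces $M_\ve$ of \cite{DPN} for small $\ve$.
\end{corollary}

In these flows a surface of large genus disappears at a point, although its tangent flow has genus zero and has no bubbles in the sense of \cite{BN}. The handles stay at distance $d\gg|t|^{1/2}$ from the origin.

We do not know whether nondegeneracy can be dropped from Theorem \ref{main}, and we do not treat translators contained in slabs. Some symmetry is needed for the hypothesis to hold in the examples. Indeed, rotation about the axis gives a decaying Jacobi field whenever $M$ is not a surface of revolution. One vertical plane of symmetry excludes that field.

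\subsection{Sketch of the proof of Theorem \ref{main}}
We start from the ``peanut'' $S_t$ of \cite{AV}, which shrinks to a point and has two tips modelled on $\PP$ at scale $\ell$. We take $k$ copies of it, and shift the time of the $j$-th copy by $a_j$ times a caloric polynomial of degree $2m-2$. This degree is the one that moves the tips by $a_j\ell$. The $k$ nested tips then match the ends of $\ell M$, and we replace them by that surface. The result is a family $\MM_t$ of closed surfaces.

The normal graph of a function $\phi$ over $\MM_t$ moves by mean curvature when
\begin{equation}\label{eqphi}
\LL\phi:=\partial_t\phi-\Delta\phi-|A|^2\phi=E+Q(\phi),\qquad E=H-V .
\end{equation}
Here $\partial_t$ is taken along normal trajectories, and $Q$ collects the nonlinear terms. All functions on $\MM_t$ will be $G$-invariant and even under $z\mapsto-z$.

In Section \ref{sec2} we define two weights on $\MM_t$: a curvature scale $h$, and the parabolic distance $\rho$ to the singularity. We put
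\[
\mu=\rho^{m-1}h,\qquad \lambda=(\rho h)^{-1},\qquad p=2m-\tfrac32 .
\]
Both $\mu$ and $\lambda$ are bounded. The first is small away from the tips, and the second is small where $|z|\gg|t|^{1/2}$. On the time interval $[t_0,0)$ we use the norms
\[
\|\phi\|_*=\sup\frac{|\phi|_{2,\alpha}}{\rho^ph},\qquad
\|f\|_{**}=\sup\frac{|f|_{0,\alpha}}{\rho^ph^3(\mu+\lambda)} .
\]
Here $\alpha\in(0,1)$ is fixed, and $|\cdot|_{j,\alpha}$ is the parabolic H\"older norm on the parabolic ball of radius $c/h$ about a point, after that ball has been dilated to unit size. In the next three statements $t_0$ is close to $0$, and $C$ does not depend on it.

\begin{prop}\label{properror}
$\|E\|_{**}\le C\,d(t_0)^{1/4}$.
\end{prop}

\begin{prop}\label{proplinear}
There is a linear operator $T$ with $\LL Tf=f$ and $\|Tf\|_*\le C\|f\|_{**}$.
\end{prop}

\begin{prop}\label{propquad}
We have $Q(0)=0$, and if $\|\phi_1\|_*,\|\phi_2\|_*\le1$, then
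\[
\|Q(\phi_1)-Q(\phi_2)\|_{**}\le C\,d(t_0)^{1/2}\|\phi_1-\phi_2\|_* .
\]
\end{prop}

The operator $T$ chooses the initial value of $\phi$ in a finite dimensional space, so as to suppress the unstable modes of the $k$ cylinders and of $M$. Between these two regions we use explicit barriers built from $H$ and $\rho$. Related uses of time translates and of powers of $H$ near degenerate neckpinches appear in \cite{ADS,CM}. As in \cite{DPN}, the a priori estimate is proved by contradiction.

Section \ref{sec2} constructs $\MM_t$, and Section \ref{sec3} proves Propositions \ref{properror} and \ref{propquad}. Sections \ref{sec4} and \ref{sec5} prove Proposition \ref{proplinear}. The two theorems are proved in Sections \ref{sec6} and \ref{sec7}.

\section{Construction of an initial approximation}\label{sec2}

\subsection{The peanut}
Let $y=z|t|^{-1/2}$ and $\tau=-\log|t|$. Let $P_j(z,t)=|t|^{j/2}\Hm_j(y)$ be the polynomial solution of $P_t=P_{zz}$ with $P_j(z,0)=z^j$. The Hermite polynomials $\Hm_j$ are the eigenfunctions of $\partial_y^2-\frac y2\partial_y$ in $L^2(e^{-y^2/4})$, with eigenvalues $-j/2$.

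We use the following theorem of Angenent and Vel\'azquez \cite{AV}; see also \cite[\S2]{ADS}. \emph{For every even $m\ge4$ there is a mean curvature flow of embedded spheres $S_t=\{r=r(z,t)\}$, $t_*\le t<0$, even in $z$, which shrinks to the origin and satisfies}
\begin{equation}\label{AV}
e^{(\frac m2-1)\tau}\Big(\frac{r(z,t)^2}{|t|}-2\Big)\longrightarrow-\frac2m\Hm_m(y)\qquad\text{\emph{locally uniformly in }}y .
\end{equation}
We have used a parabolic dilation to normalize the negative constant in front of $\Hm_m$. By parabolic regularity, \eqref{AV} also holds with derivatives. We shall move $t_*$ closer to $0$ whenever convenient.

Let $\nu$ be the inner normal. The tangent flow is a cylinder of multiplicity one, so the singularity has a mean convex neighborhood \cite{CHH}. Hence we may assume $H>0$. The flow is then noncollapsed \cite{And}: every point is touched by an interior ball of radius $c/H$. This ball must vanish by time $0$. Together with the curvature estimates of \cite{HK}, this gives
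\begin{equation}\label{HK}
H\ge c|t|^{-1/2},\qquad A=O_*(H).
\end{equation}
Here and below, $f=O_*(g)$ means that $|\partial_t^i\nabla^jf|\le C_{ij}H^{2i+j}g$ for all $i,j\ge0$. On $S_t$ we set
\[
\rho=(z^2+|t|)^{1/2},\qquad\mu=\rho^{m-1}H,\qquad\lambda=(\rho H)^{-1}.
\]
By \eqref{HK}, $H$ and $\rho$ vary by a bounded factor on parabolic balls of radius $c/H$. Moreover
\begin{equation}\label{mulambda}
\lambda\le C(1+y^2)^{-1/2},\qquad \mu+\lambda\ge(\mu\lambda)^{1/2}=\rho^{(m-2)/2}.
\end{equation}

Let $u$ be the arrival time, so that $S_t=\{u=t\}$. Then $Du=\nu/H$, and $|D^ju|\le C_jH^{j-2}$ for $j\ge1$. Put $v(z,t)=r(z,t)^2+2t$. Differentiating $r^2=v(z,u)-2u$ and using \eqref{AV}, we get
\begin{equation}\label{uz}
u_z=\frac{\nu_z}H=\frac{v_z}{2-v_t}=-P_{m-1}+o(\rho^{m-1})\qquad\text{for bounded }y .
\end{equation}

\subsection{Barriers}
Let $\LL_S=\partial_t-\Delta-|A|^2$ on $S_t$. Recall that $\LL_SH=\LL_S\nu_z=0$ and $(\partial_t-\Delta)z=0$. For a function $f(z,t)$ it follows that
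\begin{equation}\label{LfH}
\LL_S(fH)=H\big(f_t-|\nabla z|^2f_{zz}\big)-2f_z\nabla z\cdot\nabla H .
\end{equation}
Fix $q>0$. By \eqref{LfH} and the inequality $|A|^2\ge H^2/2$,
\[
|\LL_S(\rho^qH)|\le C\rho^qH^3\lambda,\qquad-\LL_S(\rho^{q-1})\ge\big(\tfrac12-C\lambda^2\big)\rho^qH^3\lambda .
\]
We choose first $K$ and then $Y$ large. The function $B_q=\rho^qH-K\rho^{q-1}$ then satisfies
\begin{equation}\label{B}
\tfrac12\rho^qH\le B_q\le\rho^qH,\qquad\LL_SB_q\ge\rho^qH^3\lambda\qquad\text{for }|y|\ge Y .
\end{equation}
Likewise $\rho^qH+K\rho^{q-1}$ is a subsolution there. Only the values $q=m-1,m,p$ will be used, and $Y$ may be enlarged later.

\begin{lemma}\label{rough}
We have $\mu\le C$, $\nu_z=O_*(\mu)$ and $\nabla H=O_*(\mu H^2)$. Also $\nu_z\ge c\mu$ for $y\le-Y$. There is $\mu_0>0$ such that, where $\mu\le\mu_0$,
\begin{equation}\label{neck}
H\le2/r,\qquad|r_z|+|r\,r_{zz}|\le C\mu .
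\end{equation}
\end{lemma}

\begin{proof}
By \eqref{uz}, $|\nu_z|\le C\mu$ for $|y|\le Y$. Comparison with $CB_{m-1}$ extends this to $|y|\ge Y$. Interior estimates give $\nu_z=O_*(\mu)$.

If $Y$ exceeds the zeros of $\Hm_{m-1}$, then $\nu_z\ge c\mu$ on $\{y=-Y\}$ by \eqref{uz}. For $c'$ small and $C$ large, the supersolution
\[
\nu_z-c'(\rho^{m-1}H+K\rho^{m-2})+CB_m
\]
is nonnegative on the parabolic boundary of $\{y\le-Y\}$, hence in this region. So $\nu_z\ge(c'-C\rho)\mu$ there. Since $\max\rho\to0$, this is the stated lower bound. It implies $\mu\le C$, because $\mu\to0$ on $\{|y|\le Y\}$.

Where $\mu$ is small we have $|\nabla z|\ge1/2$. The curvature of the meridian is then $\kappa_1=-\nabla\nu_z\cdot\nabla z/|\nabla z|^2=O_*(\mu H)$. The other principal curvature is $\kappa_2=|\nabla z|/r$, and \eqref{neck} follows. The Codazzi equation reads $\nabla\kappa_2=(\kappa_1-\kappa_2)\nabla r/r$, and $\nabla r=-\nu_z\nabla z/|\nabla z|$. Hence $\nabla H=O_*(\mu H^2)$. Where $\mu$ is not small, this estimate is contained in \eqref{HK}.
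\end{proof}

\begin{lemma}\label{lemD}
For suitable constants $\beta,K'$ and $Y$, the function $D_q=K'\rho^qH(1-e^{-\beta\mu})$ satisfies
\[
c\,\mu\rho^qH\le D_q\le C\mu\rho^qH,\qquad\LL_SD_q\ge\rho^qH^3\mu\qquad\text{for }|y|\ge Y .
\]
\end{lemma}

\begin{proof}
Regard $D_q$ as a function of $H$ and $\rho$. The chain rule gives
\[
\frac1{K'}\LL_SD_q=\rho^qH\,\beta\mu e^{-\beta\mu}\Big(|A|^2-(2-\beta\mu)\frac{|\nabla H|^2}{H^2}\Big)+O(\rho^qH^3\mu\lambda).
\]
The last term contains all derivatives of $\rho$, and its constant depends on $\beta$. We have $|\nabla H|\le C\mu H^2$ and $(2-\beta\mu)\mu^2\le8/\beta^2$. So the bracket is at least $H^2/4$ once $\beta$ is fixed large. As $\mu$ is bounded, the first term is at least $c\rho^qH^3\mu$. By \eqref{mulambda} it absorbs the second term when $Y$ is large.
\end{proof}

\subsection{The tips}
We need the convergence of the tips to $\PP$ with a rate. It will follow from a global form of \eqref{uz}.

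\begin{lemma}\label{sharp}
On all of $S_t$ we have $u_z=-P_{m-1}+O_*(\rho^m)$.
\end{lemma}

\begin{proof}
Where $\mu\le\mu_0$, \eqref{neck} gives $r\mu\le2\rho^{m-1}$ and $|v_z|\le C\rho^{m-1}$. A continuity argument starting at $z=0$ shows that, for $|y|\le2\tau$,
\[
v=O(\rho^m),\qquad\mu\le C\rho^{m-1}|t|^{-1/2}=o(1).
\]
From $r_t=r_{zz}/(1+r_z^2)-1/r$ and \eqref{neck} we get $v_t-v_{zz}=O(\mu^2)$. Let $\hat v$ be the product of $v/|t|$ with a cut-off function $\chi(y/\tau)$, equal to $1$ for $|y|\le\tau$ and to $0$ for $|y|\ge2\tau$. Then
\[
\hat v_\tau-\big(\partial_y^2-\tfrac y2\partial_y+1\big)\hat v=O(e^{-(m-2)\tau}),
\]
both in $L^2(e^{-y^2/4})$ and locally uniformly. Since $m-2>(m-1)/2$, expansion in Hermite polynomials yields
\[
\hat v=\sum_{j\le m}c_je^{(1-j/2)\tau}\Hm_j+O(e^{-(m-1)\tau/2}).
\]
By interior estimates this holds in $C^1_{loc}$ with respect to $y$. By \eqref{AV}, $c_m=-2/m$ and the other $c_j$ vanish. For bounded $y$ we obtain $v_z=-2P_{m-1}+O(\rho^m)$. Since $v_t=O(\rho^{m-2})$ there, $u_z=-P_{m-1}+O(\rho^m)$ for $|y|\le Y$.

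Now let $\psi=\nu_z+P_{m-1}H$. By \eqref{LfH} and Lemma \ref{rough},
\[
\LL_S\psi=H\nu_z^2\,\partial_z^2P_{m-1}-2\,\partial_zP_{m-1}\nabla z\cdot\nabla H=O_*(\rho^{2m-3}H^3).
\]
By \eqref{mulambda} and $m\ge4$ we have $\rho^{m-3}\le\mu+\lambda$. So the maximum principle gives $|\psi|\le C(B_m+D_m)\le C\rho^mH$ for $|y|\ge Y$. Interior estimates bound the derivatives.
\end{proof}

Let $-d(t)e_z$ be the lowest point of $S_t$, and set $\ell=d^{m-1}$. There $\nu=e_z$ and $d'=-H=-1/u_z$. Since $d^2/|t|\to\infty$, Lemma \ref{sharp} gives first $d^m=(1+o(1))m|t|$, and then
\begin{equation}\label{dell}
\ell d'=-1+O(d),\qquad\ell\ell'=O(d^{m-2}).
\end{equation}
By the derivative bounds in that lemma, the remainders keep their size under repeated application of $\ell^2\partial_t$. Note also that $\rho\le(1+o(1))d$ on $S_t$.

We introduce the \emph{tip variables}
\[
\tilde X=(\tilde x,\tilde z)=\frac{X+d\,e_z}\ell,\qquad\tilde r=\frac r\ell,\qquad \sigma=\int\frac{dt}{\ell^2},\qquad\Lambda=|\log d| .
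\]
A function on $\{\tilde r\le2\Lambda\}$ is called \emph{negligible} if it, and each of its derivatives in $(\tilde x,\sigma)$, is bounded by $Cd\Lambda^C$ for some $C$. A surface with normal velocity $V$ has, in tip variables, the normal velocity
\begin{equation}\label{Vtilde}
\tilde V=\ell V+\ell d'\,\nu_z-\ell\ell'\,\tilde X\cdot\nu .
\end{equation}

\begin{lemma}\label{tip}
The part of $S_t$ with $z<0$ and $\tilde r\le2\Lambda$ is a graph $\tilde z=\tilde F(\tilde r,\sigma)$ with $\tilde F-F$ negligible. On it, $\mu$ and $\ell H$ are comparable to $(1+\tilde r)^{-1}$. If $R_0$ is large, then $\mu\le3\ell/r$ on all of $S_t\cap\{r\ge R_0\ell\}$.
\end{lemma}

\begin{proof}
By Lemma \ref{rough}, $r$ increases with $z$ for $y\le-Y$. For $|y|\le Y$ we have $r\ge|t|^{1/2}\gg\Lambda\ell$. So the part in question is a graph.

As long as $z+d\le d^2$, Lemma \ref{sharp} gives $\ell H=(1+e)\nu_z$, where $e$ and its derivatives at scale $\ell$ are $O(d)$. In terms of $\xi=\tilde r\tilde F'(1+\tilde F'^2)^{-1/2}$, this is
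\[
\xi'=(1+e)(\tilde r^2-\xi^2)^{1/2},\qquad\xi(0)=0 .
\]
The right side decreases in $\xi\ge0$. Hence $\tilde F'$ lies between the slopes $F'((1\pm Cd)\tilde r)$ of the paraboloids with speeds $1\pm Cd$. Thus $|\tilde F'-F'|\le Cd\tilde r$. In particular $z+d\le C\ell\Lambda^2\ll d^2$, so the estimate persists up to $\tilde r=2\Lambda$. Higher space derivatives are estimated from the graph equation, with a loss of powers of $\Lambda$. Time derivatives are estimated from \eqref{dell} and \eqref{Vtilde}.

Finally, $\mu<\mu_0$ at $\tilde r=R_0$. Follow the meridian from there to $z=0$. While $\mu\le\mu_0$, \eqref{neck} gives $\mu\le2\rho^{m-1}/r\le3\ell/r\le3/R_0<\mu_0$. So this bound holds all the way.
\end{proof}

\subsection{Shifting the peanut and fitting the translator}
Let $\Pi=P_{2m-2}$. For $a\in\{a_1,\dots,a_k\}$ consider
\[
U(X,t)=u(X)-t-a\,\Pi(z,t).
\]
On a parabolic ball of radius $c/H$ about a point of $S_t$, dilated to unit size, $H^2\Pi$ is $O(\mu^2)$ in every $C^j$ norm. We fix $R_0$ large. By the implicit function theorem, the equation $U=0$ defines a normal graph $S^a_t$ over $S_t\cap\{r\ge R_0\ell\}$, with graph function $O_*(\mu^2/H)$. This surface is rotationally symmetric and even in $z$.

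Near the lower tip, $u_z/\ell-1$ and $\Pi/\ell^2-1$ are negligible. By Lemma \ref{tip}, the part of $S_t^a$ with $z<0$ and $\tilde r\le2\Lambda$ is therefore given by
\begin{equation}\label{shifted}
\tilde z=F(\tilde r)+a+\text{a negligible function}.
\end{equation}
For $\tilde r\ge\Lambda$ the $j$-th end of $M$ has the same form with $a=a_j$, because $e^{-c\Lambda^2}\ll d$.

We define the lower half of $\MM_t$ as follows.
\begin{itemize}
\item For $\tilde r\le\Lambda$ it is $\ell M-d\,e_z$.
\item For $\tilde r\ge\Lambda+1$ it is the disjoint union of the lower halves of the $S^{a_j}_t$.
\item In between, we interpolate the two graph functions of each end with a fixed cut-off function of $\tilde r-\Lambda$.
\end{itemize}
The upper half is the mirror image. Thus $\MM_t$ is a $G$-invariant immersion of the double of a compact surface of genus $g$ with $k$ boundary circles. Its genus is $2g+k-1$.

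\subsection{Summary of notation}
Over $S_t\cap\{r\ge R_0\ell\}$, the surface $\MM_t$ consists of $k$ normal graphs, called the \emph{sheets}. The $j$-th sheet differs from $S_t^{a_j}$ only where $\tilde r\le\Lambda+1$. There it differs, in tip variables, by $v_j$ and a negligible function. Both absorb any power of $\tilde r$. Hence the graph functions of the sheets are again $O_*(\mu^2/H)$.

On the sheets, $h,\rho,y,r$ denote the values of $H,\rho,y,r$ at the base point in $S_t$. We transplant $B_q$ and $D_q$ in the same way. The remaining two pieces of $\MM_t$ are the \emph{cores}, and on them we set $h=1/\ell$ and $\rho=d$. The weights vary by a bounded factor on parabolic balls of radius $c/h$. With $h$ in place of $H$ in the definition of $O_*$, we have $A,V=O_*(h)$ on $\MM_t$. Finally, the choice of $p$ means that
\begin{equation}\label{size}
\rho^ph^2=\rho^{1/2}\mu^2 .
\end{equation}

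\section{Geometric computations}\label{sec3}

\subsection{The error}
\begin{proof}[Proof of Proposition \ref{properror}]
We first compute on $S^a_t$. In this computation $\nu$ and $H$ refer to the level set of $u$ through the point. The normal of $S^a_t$ is $n=DU/|DU|$, and its error is
\[
E=\pm\frac{U_t-(I-n\otimes n):D^2U}{|DU|}.
\]
We have $(I-\nu\otimes\nu):D^2u=-1$ and $\Pi_t=\Pi_{zz}$. So the numerator equals
\[
(n\otimes n-\nu\otimes\nu):D^2u-a\Pi_{zz}n_z^2 .
\]
Now $DU=(\nu-be_z)/H$, where $b=a\Pi_zH=O_*(\rho^{m-2}\mu)$. Hence $n=\nu-b\nabla z+O_*(b^2)$ and $n_z=O_*(\mu)$. By Lemma \ref{rough},
\[
D^2u(\nu,\nabla z)=-H^{-2}\nabla z\cdot\nabla H=O_*(\mu).
\]
The numerator is therefore $O_*(\rho^{m-2}\mu^2)$, and $E=O_*(\rho^{m-2}\mu^2h)$. On the other hand, \eqref{mulambda} and \eqref{size} give
\[
\rho^ph^3(\mu+\lambda)\ge\rho^{(m-1)/2}\mu^2h .
\]
The quotient is at most $C\rho^{(m-3)/2}\le Cd^{1/2}$.

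For $\tilde r\le\Lambda+1$, the surface $\MM_t$ is, in tip variables, a negligible perturbation of the stationary surface $M$. By \eqref{translator}, \eqref{dell} and \eqref{Vtilde}, $\ell E$ and its derivatives are $O(d\Lambda^C)$. In this region $\ell\rho^ph^3\mu\ge c\,d^{1/2}\Lambda^{-4}$ and $1/h\le C\ell\Lambda$. The contribution to $\|E\|_{**}$ is at most $Cd^{1/2}\Lambda^C\le Cd^{1/4}$.
\end{proof}

\subsection{The quadratic terms}
\begin{proof}[Proof of Proposition \ref{propquad}]
Parametrize $\MM_t$ so that $\partial_tX=V\nu$. Then $\partial_t\nu=-\nabla V$. Let $\nu_\phi$ and $H_\phi$ be the normal and the mean curvature of $X+\phi\nu$. This surface moves by mean curvature exactly when
\[
\partial_t\phi+V=\frac{H_\phi+\phi\,\nabla V\cdot\nu_\phi}{\nu\cdot\nu_\phi}=H+\Delta\phi+|A|^2\phi+Q(\phi),
\]
where the last equality defines $Q$. On a parabolic ball of radius $c/h$, the quantity $Q/h$ is a smooth function of the base point and of $(h\phi,\nabla\phi,h^{-1}\nabla^2\phi)$. It vanishes to second order in these last variables, and its bounds are uniform because $A,V=O_*(h)$. If $\|\phi\|_*\le1$, the three variables are $O(\rho^{1/2}\mu^2)$ by \eqref{size}. Consequently
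\[
|Q(\phi_1)-Q(\phi_2)|_{0,\alpha}\le C\rho^{1/2}\mu^2\,\rho^ph^3\,\|\phi_1-\phi_2\|_* .
\]
Since $\mu\le C$ and $\rho\le2d$, the claim follows.
\end{proof}

\subsection{The linear operator on the sheets}
A sheet is a normal graph of size $O_*(\mu^2/H)$ over $S_t$. So its metric differs from that of $S_t$ by $O_*(\mu^2)$, and $|A|^2$ differs by $O_*(\mu^2H^2)$. The two normal time derivatives differ by a tangent vector field which is $O_*(\mu^2H)$.

Both $B_p$ and $D_p$ are $O_*(\rho^pH)$. Applying $\LL$ to them in place of $\LL_S$ therefore produces an error at most $C\mu^2\rho^ph^3$. By \eqref{B} and Lemmas \ref{lemD} and \ref{tip}, for all large $Y$ and $R$,
\begin{equation}\label{barriers}
\LL(B_p+D_p)\ge\tfrac12\rho^ph^3(\mu+\lambda),\qquad\LL D_p\ge0\qquad\text{on }\{|y|\ge Y,\ r\ge R\ell\}.
\end{equation}

\section{The Jacobi equation on the model surfaces}\label{sec4}

\begin{lemma}\label{abstractlemma}
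Let $\mathcal A$ be a self-adjoint operator whose spectrum in $[-c,\infty)$, for some $c>0$, consists of finitely many positive eigenvalues of finite multiplicity. Let $\UU$ be the sum of their eigenspaces, and let $\KK$ be a subspace whose orthogonal projection to $\UU$ is an isomorphism. Let $\Phi$ be a bounded solution of $\Phi'=\mathcal A\Phi$ on a closed unbounded interval $I$. Suppose that
\begin{equation}\label{endpoints}
\Phi\in\KK\ \text{ at a left endpoint of }I,\qquad\Phi\perp\KK\ \text{ at a right endpoint of }I .
\end{equation}
Then $\Phi=0$.
\end{lemma}

\begin{proof}
If $I$ is unbounded above, then $\Phi\in\UU^\perp$. If $I$ is unbounded below, then $\Phi\in\UU$. This settles the case $I=\R$. In the other two cases $\Phi$ vanishes at the endpoint, since $\KK\cap\UU^\perp=\UU\cap\KK^\perp=0$. Hence it vanishes identically.
\end{proof}

\subsection{The cylinders}
On the sheets write $\phi=|t|^{(p-1)/2}\Phi(y,\theta,\tau)$, where $\theta$ is the polar angle. As $t\to0$ with $y$ bounded, the equation $\LL\phi=0$ converges to $\Phi_\tau=\mathcal A_1\Phi$, where
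\[
\mathcal A_1=\partial_y^2-\tfrac y2\partial_y+\tfrac12\partial_\theta^2+\tfrac p2 .
\]
We let $\mathcal A_1$ act on the even $G$-invariant functions in $L^2(e^{-y^2/4})$ on $k$ copies of $\R\times S^1$. Its eigenvalues have the form $(p-i-j^2)/2$ with integers $i,j\ge0$. None is zero, since $p$ is not an integer. By density, we can fix a space $\KK_1$ as in Lemma \ref{abstractlemma} which consists of smooth functions with compact support.

\subsection{The translator}
Near the lower tip write $\phi=d^p\ell^{-1}\Psi(\tilde X,\sigma)$, with $\tilde X\in M$. By \eqref{dell}, the equation $\LL\phi=0$ converges on compact sets to $\Psi_\sigma=L_M\Psi$. Since $\Delta z=\nu_z^2=1-|\nabla z|^2$,
\[
e^{z/2}L_Me^{-z/2}=\Delta+|A|^2-\tfrac14(1+\nu_z^2).
\]
The potential tends to $-1/4$ at infinity, so the essential spectrum of $L_M$ lies in $(-\infty,-1/4]$. By nondegeneracy, Lemma \ref{abstractlemma} applies to $L_M$ on the $G$-invariant part of $L^2(M,e^z)$. We fix a corresponding space $\KK_2$ of smooth functions with compact support.

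Choose $z_1$ so that $\{z\ge z_1\}$ lies in the ends and $|A|^2\le1/16$ on it. There
\begin{equation}\label{exp}
L_Me^{-\gamma z}=\big(\gamma^2|\nabla z|^2-\gamma+|A|^2\big)e^{-\gamma z}\le-\tfrac18e^{-\gamma z}\qquad\text{for }\gamma=\tfrac14,\tfrac34 .
\end{equation}

\begin{lemma}\label{liouville}
Let $\Psi_\sigma=L_M\Psi$ on $M\times I$, with $I$ a closed unbounded interval. Suppose that $\Psi$ is $G$-invariant, that $|\Psi|\le C(1+r)^{-2}$, and that \eqref{endpoints} holds with $\KK=\KK_2$. Then $\Psi=0$.
\end{lemma}

\begin{proof}
On the ends, $|\nu_z|$ is a positive stationary solution comparable to $1/r$. So for each $\delta>0$ we have $|\Psi|\le\delta|\nu_z|$ outside a compact set which does not depend on $\sigma$. By \eqref{exp} and the maximum principle, for every $\sigma_0\in I$,
\[
|\Psi|\le\big(C+C_\delta e^{-(\sigma-\sigma_0)/8}\big)e^{-3z/4}+\delta|\nu_z|\qquad\text{for }z\ge z_1,\ \sigma\ge\sigma_0 .
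\]
The constants do not depend on $\sigma_0$, and $C$ does not depend on $\delta$. If $I$ is unbounded below, let $\sigma_0\to-\infty$. Otherwise take $\sigma_0=\min I$; then $\Psi(\cdot,\sigma_0)$ has compact support, and we may take $C_\delta=0$. In both cases, letting $\delta\to0$ gives $|\Psi|\le Ce^{-3z/4}$. The derivatives of $\Psi$ obey the same bound by local estimates. Thus $\Psi$ is a bounded solution in $L^2(M,e^z)$, and Lemma \ref{abstractlemma} applies.
\end{proof}

\section{Linear theory}\label{sec5}

For $t$ near $0$, the substitutions of Section \ref{sec4} turn elements of $\KK_1$ and $\KK_2$ into functions on $\MM_t$ with disjoint supports. Elements of $\KK_2$ are placed at both tips. Let $\KK(t)\cong\KK_1\oplus\KK_2$ be the resulting space. For $t_1\in[-t_0^2,0]$ we consider the problem
\begin{equation}\label{twopoint}
\begin{cases}
\LL\phi=f&\text{for }t_0<t<t_1,\\
\phi\in\KK(t_0)&\text{at }t=t_0,\\
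\Phi\perp\KK_1,\ \ \Psi\perp\KK_2&\text{at }t=t_1 .
\end{cases}
\end{equation}
The last condition is omitted when $t_1=0$. Norms are taken over the given time interval.

\begin{lemma}\label{apriori}
There is $C$ such that, for all $t_0$ close to $0$ and all $t_1\in[-t_0^2,0]$, every solution of \eqref{twopoint} with $\|\phi\|_*<\infty$ satisfies $\|\phi\|_*\le C\|f\|_{**}$.
\end{lemma}

\begin{proof}
Put $\hat\phi=|\phi|/(\rho^ph)$. Schauder estimates give $\|\phi\|_*\le C(\sup\hat\phi+\|f\|_{**})$. This holds up to the initial time, because all norms on $\KK_1\oplus\KK_2$ are equivalent. So if the lemma fails, there is a sequence of solutions $\phi_n$ with
\[
t_{0,n}\to0,\qquad\sup\hat\phi_n=1,\qquad\|f_n\|_{**}\to0 .
\]
The lengths of the time intervals tend to infinity, whether measured in $\tau$ or in $\sigma$. Fix $Y$ and $R$ so large that \eqref{barriers} holds and the initial data vanish on $\{|y|\ge Y,\ r\ge R\ell\}$.

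\smallskip
\emph{Step 1: $\hat\phi_n\to0$ uniformly on $\{|y|\le Y\}$.}
Otherwise, pick points of this region at which $\hat\phi_n\ge c$ along a subsequence, and translate their times to $\tau=0$. A further subsequence of $\Phi_n$ converges locally to a nonzero solution of $\Phi_\tau=\mathcal A_1\Phi$ on a closed unbounded interval. The limit satisfies \eqref{endpoints} with $\KK=\KK_1$. It is $O((1+|y|)^p)$, together with two derivatives, and so it is bounded in $L^2(e^{-y^2/4})$. This contradicts Lemma \ref{abstractlemma}.

\smallskip
\emph{Step 2: the intermediate region.}
Let $\beta_n\le1$ be the supremum of $\hat\phi_n$ over the cores and the parts of the sheets with $r\le R\ell$. By Step 1, \eqref{barriers} and the maximum principle,
\begin{equation}\label{middle}
|\phi_n|\le o(1)(B_p+D_p)+C\beta_nD_p\qquad\text{on }\{|y|\ge Y,\ r\ge R\ell\}.
\end{equation}
Here we used that $\mu\ge c/R$ on $\{r=R\ell\}$.

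\smallskip
\emph{Step 3: $\beta_n\to0$.}
Otherwise we argue as in Step 1, translating in $\sigma$. We obtain a nonzero solution of $\Psi_\sigma=L_M\Psi$ on a closed unbounded interval, which satisfies \eqref{endpoints} with $\KK=\KK_2$. By Lemmas \ref{lemD} and \ref{tip}, $D_p\le Cd^p\ell^{-1}\tilde r^{-2}$ near the tip. So \eqref{middle} gives $|\Psi|\le C(1+\tilde r)^{-2}$ in the limit. This contradicts Lemma \ref{liouville}.

\smallskip
Steps 1 and 3, together with \eqref{middle}, show that $\sup\hat\phi_n\to0$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proplinear}]
Let $t_1<0$. For each initial value in $\KK(t_0)$, the equation $\LL\phi=f$ has a unique solution on $[t_0,t_1]$. The conditions at $t_1$ form a square linear system for this initial value. By Lemma \ref{apriori} the homogeneous system has only the zero solution, so \eqref{twopoint} is solvable.

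We let $t_1\to0$ and pass to a subsequence. This gives a solution on $[t_0,0)$ with initial value in $\KK(t_0)$ and $\|\phi\|_*\le C\|f\|_{**}$. It is unique by the case $t_1=0$ of Lemma \ref{apriori}, and so it depends linearly on $f$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec6}

By Propositions \ref{properror}--\ref{propquad}, if $t_0$ is close to $0$ then $\phi\mapsto T(E+Q(\phi))$ is a contraction of the ball $\{\|\phi\|_*\le1\}$ into itself. Its fixed point solves \eqref{eqphi}. By \eqref{size},
\begin{equation}\label{final}
h|\phi|+|\nabla\phi|+h^{-1}|\nabla^2\phi|\le C\,d(t)^{1/2}.
\end{equation}
So the normal graphs $\Sigma(t)$ are immersed and move by mean curvature. By parabolic regularity they are smooth for $t>t_0$, with bounds on all derivatives at scale $1/h$.

The surfaces $\MM_t$ have properties (i) and (ii) by \eqref{AV} and by construction. These properties pass to $\Sigma(t)$ by \eqref{final}. On $\{r\ge R\ell\}$, Lemma \ref{tip} and \eqref{neck} give $\ell|A|\le C\ell h\le C/R$. As $R$ is arbitrary and $M$ is not flat, (ii) implies (iii). \qed

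\section{Proof of Theorem \ref{examples}}\label{sec7}

By local estimates, a solution $Z\in L^2(M,e^z)$ of $L_MZ=0$ is $O(e^{-z/2})$, and so are its derivatives. We compare $Z$ with $Ce^{-3z/4}+\delta e^{-z/4}$, using \eqref{exp}, and let $\delta\to0$. This gives
\begin{equation}\label{decay}
|Z|\le e^{-3(z-z_1)/4}\max_{\{z=z_1\}}|Z|\qquad\text{for }z\ge z_1 .
\end{equation}
We write $L$ for the operator $\Delta+\nabla z\cdot\nabla+|A|^2$ of the surface under discussion.

\subsection{Surfaces of revolution}
Take $G=O(2)$, and let primes denote derivatives in the arc length of the profile. For an invariant $Z$ as above, $J=re^z(\nu_zZ'-Z\nu_z')$ is constant, and $Z/\nu_z\to0$ along each end. If $J=0$, it follows that $Z=0$. This is the case on $\PP$, whose profile meets the axis.

Suppose that $J\ne0$ on $\WW$. Then $Z/\nu_z$ is strictly monotone on each of the two graphs that form $\WW$, so $Z$ has no zero on them. Also $Z\ne0$ on the waist, where $J=-re^zZ\nu_z'$. We may thus assume $Z>0$.

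Let $f=e^{-z}/r$, so that $f'=-(r'/r+z')f$. The principal curvatures satisfy $\kappa_2=z'/r$ and $\kappa_1+\kappa_2=r'$. Moreover $z''=\kappa_1r'$ and $r''=-\kappa_1z'$. Hence
\[
\frac{Lf}f=|A|^2-\Big(\frac{r'}r+z'\Big)'=\kappa_2^2+\frac{r'^2}{r^2}=\frac1{r^2}.
\]
The boundary terms $re^z(Zf'-fZ')$ tend to zero on the ends. Green's formula gives $\int Zfr^{-2}e^z=0$, which is impossible. This proves (a).

\subsection{The surfaces of D\'avila, del Pino and Nguyen}
The circle $\mathcal C=\PP\cap\WW$ cuts $\PP\cup\WW$ into four pieces. We use the following properties of $M_\ve$. They come from the approximation in \cite[\S2]{DPN}, the bound on the correction in \cite[\S6]{DPN}, and elliptic regularity.
\begin{enumerate}
\item $M_\ve$ has three paraboloidal ends. It is invariant under the group $G_\ve$ generated by reflections in two vertical planes, which meet at an angle comparable to $\ve$. Away from $\mathcal C$ it converges smoothly to $\PP\cup\WW$, and $z_1$ can be chosen independent of $\ve$.
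\item Dilated by $1/\ve$ near $\mathcal C$, it converges to a singly periodic Scherk surface $\mathcal S$. The axis of $\mathcal S$ is tangent to $\mathcal C$, and its wings are parallel to the four pieces.
\item In a fixed neighborhood of $\mathcal C$, and outside a tube of radius $O(\ve)$, it consists of four normal graphs over rotational translators which converge to the four pieces. The $j$-th derivatives of the graph functions are $O(\ve^{1-j}e^{-cs/\ve})$, where $s$ is the distance to the tube.
\end{enumerate}
We also use the theorem of Montiel and Ros \cite{MR}, as stated in \cite[\S4]{DPN}: a bounded periodic Jacobi field on $\mathcal S$ has the form $\nu\cdot e$ with $e\in\R^3$.

Suppose that, along a sequence $\ve\to0$, there are nonzero $G_\ve$-invariant solutions $Z_\ve\in L^2(e^z)$ of $LZ_\ve=0$. Normalize them by $\max|Z_\ve|=1$, and pass to a subsequence. Then $Z_\ve$ converges on the four pieces to a rotationally invariant Jacobi field $Z_0$. This limit satisfies \eqref{decay}. It solves an ordinary differential equation, so it is smooth up to $\mathcal C$ on each piece. After dilation, $Z_\ve$ converges to $\nu\cdot e$ on $\mathcal S$. By the reflection symmetry, $e$ is orthogonal to the axis of $\mathcal S$.

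\smallskip
\emph{Matching of values.}
Elliptic estimates give $|\nabla^jZ_\ve|\le C\ve^{-j}$. Let $\bar Z(s)$ be the angular mean of $Z_\ve$ on one of the graphs in (3). Then $(re^z\bar Z')'=O(1+\ve^{-2}e^{-cs/\ve})$, and integration from a fixed value of $s$ gives
\[
|\bar Z'|\le C(1+\ve^{-1}e^{-cs/\ve}).
\]
So the oscillation of $\bar Z$ on $[K\ve,\delta]$ is at most $C(\delta+e^{-cK})$. At points where $s/\ve\to\infty$, a blow-up of $Z_\ve$ at scale $\ve$ is a bounded harmonic function on the plane, hence a constant. By periodicity, $Z_\ve-\bar Z\to0$ at such points.

It follows that on each piece $Z_0=\nu\cdot e$ along $\mathcal C$. It also follows that $Z_0\not\equiv0$. For otherwise $e=0$, and $Z_\ve\to0$ uniformly.

We now orient $\PP$ and $\WW$ by smooth normals $\nu^\PP,\nu^\WW$, and change the sign of $Z_0$ wherever we reverse the normal. This produces continuous functions $Z^\PP$ and $Z^\WW$. Let $J^\PP$ and $J^\WW$ be the jumps of their conormal derivatives across $\mathcal C$.

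\smallskip
\emph{Matching of derivatives.}
Let $\Omega$ be the part of $M_\ve$ within distance $\delta$ of $\mathcal C$. Let $e_r,e_\theta$ be the polar unit vectors. We claim that, for $\psi=\nu_z$ and for $\psi=\nu\cdot e_r$,
\begin{equation}\label{green}
\lim_{\delta\to0}\limsup_{\ve\to0}\Big|\int_\Omega Z_\ve\,L\psi\;e^z\Big|=0 .
\end{equation}
The first case is clear, since $L\nu=0$. In the second case, $De_r=e_\theta\otimes e_\theta/r$ gives
\[
L\psi=-\frac2rA(e_\theta^\top,e_\theta^\top)+O(1).
\]
The area of $\Omega$ is $O(\delta)$, and $|A|\le C(1+\ve^{-1}e^{-cs/\ve})$. Up to $O(\delta)$, the integral therefore tends to a constant multiple of
\[
\int_{\text{one period of }\mathcal S}(\nu\cdot e)\,A(e_\theta^\top,e_\theta^\top),
\]
where $e_\theta$ is now the direction of the axis. Rotation by $\pi$ about that axis preserves $\mathcal S$ and each of its sides. It changes the sign of the first factor and preserves the second. So the integral vanishes, and \eqref{green} is proved.

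By Green's formula, \eqref{green} says that $J^\PP\nu^\PP+J^\WW\nu^\WW$ is orthogonal to $e_z$ and to $e_r$. By transversality, $J^\PP=J^\WW=0$. Thus $Z^\PP$ and $Z^\WW$ are smooth decaying Jacobi fields, and they vanish by (a). This contradiction proves (b).

\subsection{Translators from minimal surfaces}
The ends of $N$ are graphs
\[
z=\alpha_j\log r+b_j+g_j(x),\qquad D^ig_j=O(r^{-1-i}).
\]
The pairs $(\alpha_j,b_j)$ are distinct, by embeddedness and the maximum principle at infinity.

\smallskip
\emph{The approximation.}
The linearization at $F$ of the graph equation for \eqref{translator} has the radial solution
\[
\Gamma(r)=-\int_r^\infty e^{-F(s)}(1+F'(s)^2)^{3/2}\,\frac{ds}s ,\qquad \Gamma(r)=\log r+c_0+O(r^2)\ \text{ as }r\to0 .
\]
Let $\chi(r)$ be a cut-off function, equal to $1$ for $r\le1$ and to $0$ for $r\ge2$. Fix $R_1$ large. We replace the $j$-th end of $\ve N$ by the graph of
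\[
w_j=\ve\alpha_j(\Gamma-c_0-\log\ve)+\ve b_j+\ve\chi\,g_j(x/\ve),
\]
interpolating in $R_1\ve\le r\le2R_1\ve$. For $r\le1$ this changes the height by $O(\ve r^2)$. We then apply the shear $(x,z)\mapsto(x,z+F(r))$, and call the result $\tilde N$. It is embedded. Since $\Gamma$ is increasing, its ends stay at vertical distance at least $c\ve$ from one another.

Set $\varrho=\min\{1,(r^2+\ve^2)^{1/2}\}$ and $\omega=\varrho+\ve/\varrho\ge\ve^{1/2}$. On $\tilde N$ we have $|\nabla z|+\varrho|A|\le C\omega$. We claim that $\tilde E=H-\nu_z$ satisfies
\begin{equation}\label{Etilde}
|\tilde E|+\varrho|\nabla\tilde E|\le C\ve^2\varrho^{-2}e^{-3z/4}.
\end{equation}
For $r\le2R_1\ve$ this holds because $\ve N$ is minimal and our changes alter $H$ by $O(1)$. For $r\ge1$ the error is quadratic in $\ve\Gamma$, apart from a compactly supported term of size $\ve^2$.

In the remaining range we expand the graph equation about $F$. Its nonlinear part differs from that of the minimal surface equation at $w_j$ by
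\[
O\big(r|Dw_j||D^2w_j|+|Dw_j|^2\big)=O(\ve^2/r^2).
\]
Replacing $w_j$ by the height of $\ve N$ in this nonlinear part costs $O(\ve^3/r^2)$. The linear part annihilates $\Gamma$ and the constants. So it equals the Laplacian of the height of $\ve N$, up to $O(\ve^2/r)$. Since $\ve N$ is minimal, \eqref{Etilde} follows.

We use H\"older norms on balls of radius $c\varrho$, dilated to unit size, and put
\[
\|\phi\|=\sup e^{3z/4}|\phi|_{2,\alpha},\qquad\|f\|'=\sup e^{3z/4}\varrho^2\omega^{-1}|f|_{0,\alpha}.
\]
Thus $\|\tilde E\|'\le C\ve^{3/2}$.

\smallskip
\emph{The linear estimate.}
We claim that, for small $\ve$ and $G$-invariant $\phi$ of finite norm on $\tilde N$,
\begin{equation}\label{loglinear}
\|\phi\|\le C|\log\ve|\,\|L\phi\|' .
\end{equation}
If not, Schauder estimates yield a sequence $\ve\to0$ with $\sup e^{3z/4}|\phi|=1$, $\|\phi\|\le C$ and $\|L\phi\|'=o(1/|\log\ve|)$.

On each end, a subsequence of $\phi$ converges to a bounded Jacobi field on $\PP\setminus\{0\}$. The singularity is removable, and the quotient of this field by $\nu_z>0$ tends to zero at infinity. By the maximum principle the limit is zero. The barriers \eqref{exp} remain valid on $\tilde N$, with a slightly smaller constant. They show that $e^{3z/4}\phi\to0$ uniformly on $\{r\ge\delta\}$, for each $\delta>0$. After dilation by $1/\ve$, $\phi$ converges to a bounded invariant Jacobi field on $N$. By hypothesis this field is $c_1\nu_z$ for some constant $c_1$.

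To see that $c_1=0$, let $\eta$ be the outer conormal of the circle of radius $r$ in the $j$-th end, and put
\[
\mathcal F_j(r)=\oint(\nu_z\partial_\eta\phi-\phi\,\partial_\eta\nu_z)\,e^z .
\]
On any surface, $L\nu_z=-\nabla z\cdot\nabla(H-\nu_z)$. So \eqref{Etilde} gives $\int_{\{r\le1\}}|L\nu_z|=O(\ve)$. Also $\int_{\{r\le1\}}\omega\varrho^{-2}\le C$. Green's formula then yields
\begin{equation}\label{flux}
\sum_j\mathcal F_j(r)=o(1/|\log\ve|),\qquad\text{uniformly for }2R_1\ve\le r\le1 .
\end{equation}
Let $\zeta_j(r)$ be the angular mean of $\phi/\nu_z$ on the $j$-th end. Then $\mathcal F_j=2\pi r\zeta_j'+O(\omega)$. We integrate \eqref{flux} against $dr/r$ over $[K\ve,1/K]$ and let $\ve\to0$. Since $\zeta_j(K\ve)\to c_1$ and $\zeta_j(1/K)\to0$, we find $c_1=O(1/K)$. As $K$ is arbitrary, $c_1=0$.

Finally, fix $K$ large. On the necks $K\ve\le r\le1/K$ we have
\[
L(1-r-\ve/r)\le-c\,\omega/r^2 .
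\]
Since $\phi\to0$ on their boundaries, this barrier gives $\phi\to0$ on the necks as well. The contradiction proves \eqref{loglinear}.

\smallskip
\emph{Conclusion.}
As in Section \ref{sec4}, $L$ is a self-adjoint Fredholm operator in $L^2(\tilde N,e^z)$. By the barriers \eqref{exp}, an $L^2$ solution of $L\phi=f$ has finite norm $\|\phi\|$ whenever $\|f\|'<\infty$. Hence \eqref{loglinear} shows that $L$ is invertible on $G$-invariant functions.

For the normal graph of $\phi$, the quantity $H-\nu_z$ equals $\tilde E+L\phi+\tilde Q(\phi)$. When $\|\phi\|\le c\ve$, the term $\tilde Q$ is quadratic with coefficients $O(\varrho^{-3})$. Since $\varrho\omega\ge\ve$,
\[
\|\tilde Q(\phi_1)-\tilde Q(\phi_2)\|'\le C\ve^{-1}(\|\phi_1\|+\|\phi_2\|)\,\|\phi_1-\phi_2\| .
\]
The contraction principle gives a solution with $\|\phi\|\le C\ve^{3/2}|\log\ve|=o(\ve)$. Its graph $N_\ve$ is therefore an embedded translator with paraboloidal ends, and $\ve^{-1}N_\ve\to N$.

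At this solution the derivative of $\tilde Q$ has norm $O(\ve^{1/2}|\log\ve|)$. By \eqref{loglinear}, the linearized equation is injective. Let $Z\in L^2(e^z)$ be a $G$-invariant Jacobi field of $N_\ve$. By \eqref{decay}, $Z/(\nu\cdot\nu_\phi)$ has finite norm, and it solves the linearized equation. Hence $Z=0$, and (c) is proved. \qed

\end{document}
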